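\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ti}{\tilde}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gam}{\gamma}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}

\begin{document}

\title[Inverse Eigenvalue Problems with Trapped Rays]{Inverse Eigenvalue Problems for Spherically Symmetric Media with Trapped Rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

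\keywords{Inverse spectral theory, radial wave speed, low velocity zones, determinant method}
\subjclass[2020]{Primary 35R30, 34A55; Secondary 58J53, 34E20, 11P21}

\begin{abstract}
We study the operator $c(r)^2(-\Delta+q(r))$ on the unit ball, assuming that the boundary is strictly convex and that $r/c(r)$ is maximal only there. The Herglotz condition is not imposed, so rays may be trapped. We show that a single spectrum, without angular momentum labels, determines $c$, $q$, and the boundary condition if the medium is smooth and the critical points of $r/c(r)$ are nondegenerate. Arbitrary critical points are allowed for coefficients which are analytic near the boundary. In dimension three and higher we also obtain generic uniqueness, given the surface speed, for media which are merely bounded and measurable in the interior.
\end{abstract}

\maketitle

\section{Introduction}

In the scalar model of a spherically symmetric body, the free oscillations are the eigenfunctions of
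\be\label{H}
H=c(r)^2\big(-\Delta+q(r)\big),\qquad r=|y|<1,\quad y\in\R^d,\quad d\ge2,
\ee
with a Dirichlet or Robin boundary condition. Here $c$ is the wave speed, and $q$ accounts for a potential or a variable density. Spherical harmonics split $H$ into one Sturm--Liouville operator for each angular momentum $l$. For $c=1$ these are the perturbed spherical Schr\"odinger operators, and Kostenko, Sakhnovich, and Teschl \cite{kst} proved that, for fixed $l$, the potential is determined by two spectra or by one spectrum and norming constants. Carlson and Shubin \cite{cs} and Rundell and Sacks \cite{rs} replaced the additional data by eigenvalues for a second value of $l$. Gobin, Gr\'ebert, Helffer, and Nicoleau \cite{gghn}, building on Ramm \cite{ra}, showed that the Dirichlet spectra for a M\"untz set of angular momenta suffice. In all these works one is told which eigenvalue belongs to which $l$. The spectrum of $H$ itself carries no such labels.

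The closest results on the unlabelled problem are due to de Hoop, Ilmavirta, and Katsnelson. They proved that there are no isospectral deformations of $c$ \cite{hik1}, and extended this to layered media \cite{hik2} and to the density \cite{hik3}. Their method is a trace formula. It needs nondegeneracy of the periodic rays and, in each layer, the Herglotz condition $(r/c)'>0$. For closed surfaces of revolution, uniqueness was obtained by Br\"uning and Heintze \cite{bh} under a mirror symmetry and by Zelditch \cite{ze} for a class of analytic surfaces with one equator.

Our aim is uniqueness without the Herglotz condition. When it fails there are low velocity zones which trap rays, and travel times no longer determine $c$ \cite{gm}. There are even distinct media whose Bohr--Sommerfeld rules agree to all orders (Remark~\ref{rem:flip}), so these rules cannot decide the question. We will only assume that the boundary is strictly convex and is the longest of the concentric spheres, that is,
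\be\label{cond}
\Big(\frac rc\Big)'(1)>0,\qquad \frac{r}{c(r)}<\frac1{c(1)}\quad\text{for } r<1.
\ee
Within this class we show (Theorem~\ref{main}) that the spectrum of a smooth medium determines $c$, $q$, and the boundary condition whenever $r/c$ has only nondegenerate critical points. This is an open and dense condition, and it allows any number of low velocity zones. If the coefficients are analytic or known near the boundary, no condition on the critical points is needed. In both cases the competing medium may be merely measurable in the interior, provided it has the same surface speed. For $d\ge3$ both media may be of this rough kind, as long as one of them has few accidental degeneracies. This holds for all but countably many Robin parameters. We do not know whether \eqref{cond}, or these side conditions, can be dropped altogether.

The proof uses no trace formula. We first recover the labels of the whispering gallery modes. Their Bohr--Sommerfeld series diverges, hence is not algebraic, and the counting method of Bombieri and Pila \cite{bp} and Pila and Wilkie \cite{pw} then shows that almost all coincidences with other eigenvalues come from affine maps of the quantum numbers. Two affine invariants separate the whispering gallery modes from the deeper ones. This determines the medium near the boundary. The exponentially small tails of the same modes, together with Simon's local Borg--Marchenko theorem \cite{si}, determine the rest.

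\section{The radial wave operator}

We consider \eqref{H} in $L^2(c^{-2}dy)$ with the boundary condition $\partial_r\psi+\beta\psi=0$ at $r=1$, where $\beta=\infty$ stands for the Dirichlet condition.

\begin{hypothesis}\label{hyp}
The functions $c,q\in L^\infty(0,1)$ are real-valued and smooth near $r=1$, and $c$ has a positive lower bound. Moreover, $(r/c)'(1)>0$ and
\[
\esssup_{0<r<\rho}\frac r{c(r)}<\frac1{c(1)}\quad\text{for every }\rho<1.
\]
\end{hypothesis}

We call $H$ \emph{smooth} if $c(|y|)$ and $q(|y|)$ are smooth on the closed ball.

Put $r=\E^{-x}$ and $\psi=r^{1-d/2}\phi(x)Y_l$, with a spherical harmonic $Y_l$ of degree $l$. Then $H\psi=k^2\psi$ becomes
\be\label{ode}
-\phi''+(\nu^2+p)\phi=k^2w\phi,\quad x>0,\qquad \phi'(0)=\sigma\phi(0),
\ee
where
\[
w=\frac{r^2}{c^2},\qquad p=r^2q,\qquad \nu=l+\frac d2-1,\qquad \sigma=\beta+1-\frac d2.
\]
A \emph{mode} is a pair $(\nu,k)$, $k>0$, for which $k^2$ is an eigenvalue of \eqref{ode}. Its \emph{level} is $E=\nu^2/k^2$. Its \emph{weight} $h_\nu\asymp(1+\nu)^{d-2}$ is the dimension of the space of spherical harmonics of degree $l$. The multiplicity of $k^2$ as an eigenvalue of $H$ is the total weight of the modes with this $k$.

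Let $n(\nu,k)$ be the number of eigenvalues of \eqref{ode} below $k^2$. For $k\ge1$, comparison with the Bessel operator gives $n(\nu,k)=O(k)$ uniformly in $\nu$, and $n(\nu,k)=0$ for $\nu>Ck$.

We write
\[
R^2=w(0),\qquad \gam=-w'(0)>0,\qquad t=R^2-E,\qquad Q=w-E.
\]
Fix $t_0,X_0>0$ such that $w,p$ are smooth with $w'<0$ on $[0,X_0]$ and $w\le R^2-2t_0$ beyond $X_0$. Levels with $0<t\le t_0$ are called \emph{shallow}, and those with $0<E<R^2-t_0$ are called \emph{deep}. A level is \emph{regular} if it is shallow, or if $H$ is smooth and it is deep and not a critical value of $w$. For regular $E$ the set $\{w>E\}$ has finitely many components, the \emph{wells}. The one containing $x=0$ is the \emph{outer} well, and it is the only one if $E$ is shallow. The inner wells correspond to trapped rays.

The following form of the Bohr--Sommerfeld rules is classical (cf.\ \cite{cdv, ol}). A proof is included in Appendix~\ref{app}.

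\begin{lemma}\label{lemBS}
Assume Hypothesis \ref{hyp} and let $E=\nu^2/k^2$ range over a compact interval of regular levels. For each well there is a smooth function
\be\label{N}
N(\nu,k)\sim\sum_{j\ge0}k^{1-2j}S_j(E),\qquad k\to\infty,
\ee
whose expansion can be differentiated termwise, such that
\be\label{count}
\sum_{\rm wells}\lfloor N+\mu_0-\eps(k)\rfloor\le n(\nu,k)\le\sum_{\rm wells}\lfloor N+\mu_0+\eps(k)\rfloor,\qquad \eps(k)=O(k^{-\infty}).
\ee
Here $\mu_0=\frac12$ for an inner well. For the outer well $\mu_0=\frac14$ if $\beta=\infty$ and $\mu_0=\frac34$ otherwise. With integrals taken over the well, $\pi S_0=\int Q^{1/2}dx$ and
\be\label{S1}
\pi S_1=-\alpha\gam t^{-3/2}-\sigma t^{-1/2}-\frac1{24}\frac{d}{dE}\int w''Q^{-1/2}dx-\frac12\int p\,Q^{-1/2}dx.
\ee
The first two terms occur only for the outer well. We have $\alpha=-\frac7{48}$ if $\beta\ne\infty$, while for $\beta=\infty$ we have $\alpha=\frac5{48}$ and the second term is absent.

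For shallow levels $S_j=t^{3/2-3j}s_j(t)$, where $s_j\in C^\infty[0,t_0]$, and the series $\sum s_j(0)z^j$ has radius of convergence zero.
\end{lemma}

To leading order $\partial_kN$ equals
\[
\Pi(E)=S_0-2ES_0'=\frac1\pi\int w\,Q^{-1/2}dx>0.
\]
Hence the equation $N(\nu,k)=\mu$ can be solved for large $k$ in the form
\[
k=K(v)\sim K_1(v)+K_{-1}(v)+K_{-3}(v)+\cdots,\qquad v=(\nu,\mu),
\]
with $K_j$ homogeneous of degree $j$. Every $v$ in the domain of $K$ can be written uniquely as $K_1(v)\,(\sqrt E,S_0(E))$. We call this $E$ the level of $v$, and we regard functions of $E$ as homogeneous functions of degree zero in $v$.

A \emph{label} consists of a well and a point $v$ of the lattice $(\Z+\frac d2)\times(\Z-\mu_0)$. By \eqref{count}, for large $k$ the modes and the labels are in one-to-one correspondence, in such a way that $\nu$ is preserved and
\be\label{label}
k=K(v)+O(k^{-\infty}).
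\ee
Here and below, compact intervals of regular levels are tacitly enlarged a little, which takes care of their endpoints. Since $d\nu\,d\mu=\Pi\,k\,dk\,d\sqrt E$, the labels are distributed over the levels with density proportional to $\Pi\,d\sqrt E$.

\begin{lemma}\label{lembad}
Assume Hypothesis \ref{hyp} and let $\eps>0$. There is a $\delta>0$ such that the modes with $k\le T$ and $E>R^2-\delta$ have total weight at most $\eps T^d$ for large $T$. If $H$ is smooth, there is a finite union $\cE$ of compact intervals of regular levels such that the same is true for the modes with $k\le T$ and $E\notin\cE$.
\end{lemma}

\begin{proof}
For regular $E$ we have $n(\nu,\nu/\sqrt E)=\nu A(E)+O(1)$, where
\[
A(E)=\frac1\pi\int_0^\infty (w/E-1)_+^{1/2}dx.
\]
So, up to $O(T^{d-1})$, the modes with $k\le T$ and level above a regular $E_1$ have weight at most $CA(E_1)T^d$. Those between two regular levels $E_1<E_2$ have weight at most $C(A(E_1)-A(E_2))T^d$, and those below $\delta$ have weight at most $C\delta^{(d-1)/2}T^d$. It remains to note that $A$ is absolutely continuous on $[\delta,R^2]$, that $A(R^2)=0$, and that for smooth $H$ the critical values in $[\delta,R^2]$ form a compact null set by Sard's theorem.
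\end{proof}

With primes denoting derivatives in $E$, we attach to every well the functions
\be\label{J}
J=2K_1K_{-1}=-\frac{2S_1}{\Pi},\qquad J^*=\frac{2E\,\Pi\,(J')^2}{\Pi'},
\ee
the second one being defined where $\Pi'\ne0$. For shallow levels Lemma~\ref{lemBS} gives
\be\label{shallow}
S_0\simeq\frac{2t^{3/2}}{3\pi\gam},\qquad \Pi\simeq\frac{2R^2t^{1/2}}{\pi\gam},\qquad J\simeq\frac{\alpha\gam^2}{R^2t^2},
\ee
where $\simeq$ means equality up to a factor which is smooth up to $t=0$ and equals $1$ there. In particular, $|J^*|\asymp t|J|^3$ for small $t$. We decrease $t_0$ such that $J$, $J'$, and $\Pi'$ have no zeros for $0<t\le t_0$.

The next lemma, also proved in Appendix~\ref{app}, says that deep levels behave differently.

\begin{lemma}\label{lemdeep}
Assume Hypothesis \ref{hyp} and let $H$ be smooth. Then $J$ is bounded near $E=0$, and the following holds for the regular deep levels.
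\begin{enumerate}
\item[(i)] If all critical points of $w$ are nondegenerate, there is a constant $C$ such that, for every level and well, either $|J|\le C$, or $\Pi'\neq0$ and $|J^*|\ge|J|^3$.
\item[(ii)] In any case $\sum_{\rm wells}\int_{\{|J|\ge\Lambda\}}\Pi\,dE=O(\Lambda^{-7/8})$ as $\Lambda\to\infty$.
\end{enumerate}
\end{lemma}

Finally, we turn the divergence in Lemma~\ref{lemBS} into a quantitative transcendence statement. Put $Y(\xi,k)=k^{-1}N(k\xi,k)$ for shallow $E=\xi^2$. Given $D\ge1$, let
\[
\cW(\xi,k)\sim\sum_{j\ge0}k^{-2j}W_j(\xi)
\]
be the Wronskian with respect to $\xi$ of the functions $\xi^aY^b$, $a+b\le D$.

\begin{lemma}\label{lemtr}
Assume Hypothesis \ref{hyp}. For every $D$ there is a $j_0$ such that $W_{j_0}\ne0$ for all sufficiently small $t>0$.
\end{lemma}

\begin{proof}
Replacing $\xi$ by $\tau=R-\xi$ changes the Wronskian at most by a sign. We have $S_j=\tau^{3/2-3j}\hat s_j(\tau)$ with $\hat s_j$ smooth and $\hat s_j(0)=(2R)^{3/2-3j}s_j(0)$. Therefore $W_j=\tau^{e-3j}(\omega_j^0+O(\tau))$, where $e$ depends only on $D$ and $\sum_j\omega_j^0k^{-2j}\tau^{e-3j}$ is the Wronskian formed with the formal series
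\[
Y_0=\tau^{3/2}\Phi(k^{-2}\tau^{-3}),\qquad \Phi(z)=\sum_j\hat s_j(0)z^j,
\]
in place of $Y$.

Suppose that all $\omega_j^0$ vanish. Then the elements $\tau^aY_0^b$ of the differential field $\R(\tau^{1/2})((k^{-1}))$ are linearly dependent over its field of constants $\R((k^{-1}))$. Give $\tau$ degree $2$ and $k^{-1}$ degree $3$, so that $Y_0$ is homogeneous of degree $3$. Each homogeneous component of the linear relation is a finite sum and vanishes separately. Setting $\tau=1$ in a nontrivial component shows that $\Phi$ is algebraic. But algebraic power series converge, and $\Phi$ does not.
\end{proof}

\section{Coincidences between eigenvalues}

Let $\ti H$ be a second operator satisfying Hypothesis \ref{hyp}. All objects belonging to it carry a tilde. For a compact interval $I$ of shallow values of $t$, let $U_T(I)$ be the set of labels $u$ of $\ti H$ with $t(u)\in I$ and $T\le\ti K_1(u)\le2T$. We will show that, as a rule, $\ti K(u)$ can be very close to $K(v)$ only if $J$ and $J^*$ take nearly the same values at $u$ and $v$.

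We use the Yomdin--Gromov lemma \cite{gr}, \cite[Sect.~5]{pw}: a semialgebraic subset of $[0,1]^n$ of dimension at most $s$ is the union of images of $(0,1)^s$ under maps of $C^2$ norm at most one, and the number of maps is bounded in terms of $n$ and the complexity of the set (the number and degrees of the defining polynomials). Throughout this section $\eta=\frac1{100}$ and $L=T^{1/10}$.

\begin{lemma}\label{lemroot}
Let $F$, depending on $T$, be a smooth real function on a cube of side $T^{-\eta}$ in $\R^n$ whose derivatives of every order are $O(T^{M'})$ for a fixed $M'$. Fix $M_1,j_1\ge1$ and put $M_2=M_1+11j_1$. Then for large $T$ the points at which
\[
|F|\le T^{-M_2},\qquad \max_{j\le j_1}|\partial_1^jF|\ge T^{-M_1}
\]
lie within $T^{-10}$ of a semialgebraic set of dimension less than $n$, whose complexity is bounded independently of $T$.
\end{lemma}

\begin{proof}
Let $F^*$ be the Taylor polynomial of $F$ at the center of the cube, of a fixed degree $n_1$ so large that $F-F^*$ and its derivatives up to order $j_1$ are at most $T^{-M_2}$. A polynomial $g$ in one variable of degree at most $n_1$ has a complex root within $n_1|g(z)/g^{(j)}(z)|^{1/j}$ of $z$, as one sees by differentiating its factorization. Hence the points in question lie within $4n_1T^{-11}$ of
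\[
\{(\re z,y')\,:\,z\in\C,\ y'\in\R^{n-1},\ F^*(z,y')=0,\ F^*(\cdot,y')\not\equiv0\}.
\]
This set is semialgebraic and has finite fibers over $y'$.
\end{proof}

\begin{theorem}\label{thmcount}
There is a $t_1>0$, depending only on $\ti H$, with the following property. Let $I\subset(0,t_1]$ be a compact interval, and fix a well of $H$ over a compact interval of regular levels. Then there is an $M$ such that, for all $u\in U_T(I)$ with $o(T^2)$ exceptions, every label $v$ of this well with $|K(v)-\ti K(u)|\le T^{-M}$ satisfies $\Pi'(v)\ne0$ and
\be\label{JJ}
J(v)=\ti J(u)+O(T^{-3/2}),\qquad J^*(v)=\ti J^*(u)+O(T^{-1/2}).
\ee
\end{theorem}

\begin{proof}
Let $D$ be the absolute constant found in Step 1, and choose $t_1\le\ti t_0$ such that Lemma~\ref{lemtr} applies to $\ti H$ on $(0,2t_1]$. The exponent $M$ will be increased finitely many times. By a \emph{pair} we mean a point $(u,v)\in\frac14\Z^4$ formed by labels as in the statement with $|K(v)-\ti K(u)|\le T^{-M}$. Write $u=(\nu,\mu)$ and use $y=(\nu,v)/T\in\R^3$ as a parameter. Every pair lies within $O(T^{-M})$ of
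\[
Z(y)=\big(\nu,\ti N(\nu,K(v)),v\big),
\]
and all derivatives of $Z$ are $O(T)$. We cover the relevant values of $y$ by $O(T^{3\eta})$ cubes of side $T^{-\eta}$.

\emph{Step 1: an auxiliary polynomial.} (This use of the box principle follows Wilkie \cite{wi}.) Fix a cube. Let $P$ be a polynomial in four variables of degree at most $D$ with integer coefficients in $[0,T^D]$. There are at least $T^{D\binom{D+4}4}$ of them. All derivatives of $P\circ Z$ are $O(T^{2D})$. So on the cube $P\circ Z$ differs by $O(T^{-1})$ from its Taylor polynomial of degree $n_2=(2D+1)/\eta$. The Taylor coefficients can be sorted into $O(T^{(2D+1)\binom{n_2+3}3})$ boxes of side $T^{-1}$.

The first exponent is of order $D^5$ and the second of order $D^4$. Hence for a large absolute $D$ two polynomials fall into the same box. Their difference, again called $P$, is nonzero and satisfies $P\circ Z=O(T^{-1})$ on the cube. At a pair belonging to the cube, $P(u,v)\in4^{-D}\Z$ is $O(T^{-1}+T^{2D-M})$. For $M>2D$ we conclude that
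\be\label{Pzero}
P(u,v)=0,\qquad P(Z(y))=O(T^{2D-M}).
\ee

\emph{Step 2: reduction to surfaces.} We have
\[
(k^3\partial_k)^{j_0}\ti\cW=(-2)^{j_0}j_0!\,\ti W_{j_0}+O(k^{-2}),
\]
so some $k$-derivative of $\ti\cW$ of order at most $j_0$ is bounded below by a power of $T$. Apply Lemma~\ref{lemroot} to $\ti\cW$ in the variables $(k/T,\xi)$. We obtain an $M_0$ such that the points $u$ with $|\ti\cW(\nu/\ti K(u),\ti K(u))|\le T^{-M_0}$ lie within distance one of curves of total length $O(T^{1+2\eta})$. We discard these $o(T^2)$ points.

Consider a remaining pair for which the polynomial $P(\cdot,v)$ is not identically zero. Then one of its coefficients has modulus at least $4^{-D}$. The derivatives $\partial_\nu^j(P\circ Z)$, $j<\binom{D+2}2$, arise from these coefficients by applying the Wronskian matrix of the functions $\nu^a\ti N(\nu,K(v))^b$. Its entries are polynomially bounded in $T$, and for large $M$ its determinant is bounded below by a power of $T$. By Cramer's rule one of these derivatives has modulus at least $T^{-M_1}$, with $M_1$ independent of $M$. For large $M$, \eqref{Pzero} allows us to apply Lemma~\ref{lemroot} to $P\circ Z$.

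The $y$ with $P(\cdot,v)\equiv0$ form an algebraic set of dimension at most two. Altogether, the parameters $y$ of all remaining pairs in the cube lie within $T^{-10}$ of a semialgebraic set of dimension at most two and of bounded complexity.

\emph{Step 3: reduction to planes.} Parametrize the part of this set near the cube by the Yomdin--Gromov lemma, compose with $Z$, and divide the parameter squares into squares of side $L/T$. This distributes all remaining pairs among $O(T^{2+3\eta}L^{-2})$ \emph{cells}. Each cell has diameter $O(L)$ and lies within $O(L^2/T)$ of an affine plane. The $3\times3$ minors formed from differences of points of a cell are thus integers of size $O(L^4/T)$, and they vanish. So each cell lies in an affine plane.

The cells with at most $L^{3/2}$ distinct points $u$ account for $O(T^{2+3\eta}L^{-1/2})=o(T^2)$ such points, which we discard. In any other cell the points $u$ are not collinear. If $(u,v)$ is one of its pairs, all its pairs therefore have the form $(u+z,v+Bz)$. Here $B$ is a quotient of two integer matrices with entries $O(L)$, so that $b=\det B=O(L^2)$.

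Let $g(z)$ be the Taylor polynomial of degree $20$ of $\ti K(u+z)-K(v+Bz)$. At the points of the cell both $z$ and $Bz$ are $O(L)$, and so $g(z)=O(L^{21}T^{-20})$ if $M\ge20$. These $z$ are more than $L^{3/2}$ integer points in a square of side $O(L)$. Hence there are $21$ rows containing $21$ of them each. Lagrange interpolation in both variables shows that the coefficients of $g$ are $O(L^{61}T^{-20})$. In particular,
\be\label{jets}
\nabla\ti K(u)=B^{\top}\nabla K(v)+O(T^{-10}),\qquad \ti K''(u)=B^\top K''(v)B+O(T^{-10}).
\ee

\emph{Step 4: affine invariants.} Put $\kappa[K]=K''(\zeta,\zeta)$ with $\zeta=(-\partial_2K,\partial_1K)$. Differentiating along the level curves of $K_1$ gives
\be\label{kappa}
\kappa[K_1]=\frac{2\Pi'}{K_1\Pi^3},\qquad J^*=\frac{K_1\det(\nabla K_1,\nabla J)^2}{\kappa[K_1]}.
\ee
Moreover, $\kappa[K]=\kappa[K_1]+O(T^{-3})$, and $|\kappa[\ti K]|\asymp T^{-1}$ since $\ti\Pi'\neq0$. The vectors $v$ and $(-\partial_2K_1,\partial_1K_1)/K_1$ form a unimodular basis. By Euler's identity the diagonal entries of $K''$ in this basis are $2K_{-1}+O(T^{-3})$ and $K_1^{-2}\kappa[K]+O(T^{-5})$, and the off-diagonal entries are $O(T^{-3})$. Thus
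\be\label{inv}
K^3\det K''=J\,\kappa[K]+O(T^{-3}),
\ee
and likewise for $\ti K$.

Under the substitution $B$, both $\det K''$ and $\kappa[K]$ are multiplied by $b^2$. Hence \eqref{jets} and \eqref{inv} yield
\[
b^2\kappa[K_1](v)=\kappa[\ti K_1](u)+O(L^4T^{-3}),\qquad J(v)=\ti J(u)+O(L^4T^{-2}).
\]
In particular, $\Pi'(v)\ne0$, and the first part of \eqref{JJ} holds.

The last relation is valid for all pairs of the cell. Using it at three pairs with non-collinear $u$, we find $\nabla\ti J(u)=B^\top\nabla J(v)+O(L^5T^{-2})$. Consequently
\[
b\det(\nabla K_1,\nabla J)(v)=\det(\nabla\ti K_1,\nabla\ti J)(u)+O(L^5T^{-2}).
\]
The determinant on the right is $O(T^{-1})$, so \eqref{kappa} gives $J^*(v)=\ti J^*(u)+O(L^5T^{-1})$.
\end{proof}

\section{Uniqueness results}

We can now prove our main result.

\begin{theorem}\label{main}
Let $H$ and $\ti H$ satisfy Hypothesis \ref{hyp} and have the same eigenvalues, counted with multiplicity. Unless both are smooth, assume in addition that $c(1)=\ti c(1)$. Then $c=\ti c$ and $q=\ti q$ almost everywhere, and $\beta=\ti\beta$, in each of the following cases:
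\begin{enumerate}
\item[(i)] $H$ is smooth and all critical points of $r/c(r)$ are nondegenerate.
\item[(ii)] $H$ is smooth and neither $c-\ti c$ nor $q-\ti q$ changes sign in some neighborhood of $r=1$. This holds, for example, if these differences are analytic near $r=1$.
\item[(iii)] $d\ge3$, and the eigenvalues of $H$ below $T^2$ which belong to more than one angular momentum have total multiplicity $o(T^d)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A smooth $H$ is unitarily equivalent to a Schr\"odinger operator for the metric $c^{-2}dy^2$, with a Dirichlet or Robin condition. The second coefficient of its heat trace is, up to a sign and a dimensional constant, the volume of the boundary \cite{bg}. So $R=\ti R$ in all cases.

\emph{Step 1: most shallow modes of $\ti H$ are matched with shallow modes of $H$.} Let $I\subset(0,t_1]$ be a compact interval, where $t_1$ will be decreased several times. Each $u\in U_T(I)$ labels a mode of $\ti H$ of weight $\asymp T^{d-2}$, with constants independent of $I$. A \emph{partner} of $u$ is a mode of $H$ with the same $k$. The equality of multiplicities implies the following:
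\begin{quote}
If a set $\cB$ of modes of $H$ has total weight at most $\eps T^d$, then at most $C\eps T^2$ points $u\in U_T(I)$ have all their partners in $\cB$.
\end{quote}
If a partner has the label $v$, then $K(v)-\ti K(u)=O(T^{-\infty})$ by \eqref{label}. Thus Theorem~\ref{thmcount} applies to the partners with level in any fixed compact set of regular levels.

In case (i), let $\cB$ consist of the modes with $k\le3T$ and level outside the set $\cE$ of Lemma~\ref{lembad}. All but $C\eps T^2+o(T^2)$ points $u$ have a partner whose label $v$ satisfies \eqref{JJ}. If $t_1$ is small, then $|\ti J(u)|$ is large and $|\ti J^*(u)|\le\frac12|\ti J(u)|^3$. So $v$ is shallow by Lemma~\ref{lemdeep}~(i).

In case (iii), let $\cB$ consist of the modes with $k\le3T$ which have level above $R^2-\delta$ or share their eigenvalue with another angular momentum. If $u=(\nu,\mu)$ has a partner $(\nu',k)\notin\cB$, then $h_{\nu'}$ is the full multiplicity of $k^2$, whence $h_{\nu'}\ge h_\nu$. Since $d\ge3$, this means $\nu'\ge\nu$. For $t_1<t_0$ the partner is therefore shallow. Again all but $C\eps T^2+o(T^2)$ points $u$ have a shallow partner satisfying \eqref{JJ}.

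In case (ii), take $I=[\tau,2\tau]$. By \eqref{shallow}, $\#U_T(I)\asymp\tau^{3/2}T^2$ and $|\ti J|\ge2\Lambda$ on $I$, where $\Lambda\asymp\tau^{-2}$. Add to the set $\cB$ of case (i) the modes with a deep label and $|J|\ge\Lambda$. By Lemma~\ref{lemdeep}~(ii) they have weight at most $C\tau^{7/4}T^d+o(T^d)$. Choosing $\eps=\tau^{7/4}$, we see that all but a proportion $O(\tau^{1/4})$ of the points $u$ have a shallow partner satisfying \eqref{JJ}.

\emph{Step 2: the matching preserves the labels.} By Step 1, $J$ and $\ti J$ have the same sign for small $t$. Hence $\alpha=\ti\alpha$, so either both boundary conditions are Dirichlet or neither is, and the two lattices of shallow labels coincide. View $S_0$, $J$, and $\xi=\sqrt{R^2-t}$ as functions of $t$. By \eqref{shallow} the equation $J(\chi(t))=\ti J(t)$ defines a function $\chi$ which is smooth on $[0,t_1]$, with $\chi(0)=0$ and $\chi'(0)=\gam/\ti\gam$. Define a homogeneous map $\Psi$ of degree one by
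\[
\Psi\big(k\,\xi(t),k\,\ti S_0(t)\big)=\big(k\,\xi(\chi(t)),k\,S_0(\chi(t))\big).
\]
Call $u$ \emph{good} if it has a shallow partner whose label satisfies $|v-\Psi(u)|\le T^{-1/3}$. Since $K_1(v)=\ti K_1(u)+O(T^{-1})$, any shallow partner satisfying \eqref{JJ} makes $u$ good for large $T$. Thus, for large $T$, at least nine tenths of $U_T(I)$ is good. This holds for every $I\subset(0,t_1]$ in cases (i) and (iii), and for $I=[\tau,2\tau]$ with small $\tau$ in case (ii).

The Jacobian matrix $D\Psi$ depends only on $t$. Let $G$ be the relatively closed set of those $t\in(0,t_1]$ for which its entries are integers. For a positive proportion of $U_T(I)$ the three points $u$, $u+(1,0)$, and $u+(0,1)$ are good. Taking differences shows that $D\Psi(u)$ is then within $o(1)$ of an integer matrix. Hence $G\cap I$ has positive measure. In cases (i) and (iii) we get $G=(0,t_1]$. In all cases $G$ has accumulation points arbitrarily close to $0$, and at these points $\frac d{dt}D\Psi=0$.

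Write $D\Psi=(a_{ij})$, $\xi_\chi=\xi\circ\chi$, and $S_\chi=S_0\circ\chi$. With dots denoting derivatives in $t$,
\[
D\Psi=\frac1{\xi\dot{\ti S}_0-\dot\xi\ti S_0}
\begin{pmatrix}\xi_\chi&\dot\xi_\chi\\ S_\chi&\dot S_\chi\end{pmatrix}
\begin{pmatrix}\dot{\ti S}_0&-\dot\xi\\ -\ti S_0&\xi\end{pmatrix}.
\]
By \eqref{shallow} we have $a_{11}\to1$, $a_{21}\to0$, and $a_{22}\to(\gam/\ti\gam)^{1/2}$ as $t\to0$, while $a_{12}=t^{-1/2}g(t)$ with $g$ smooth up to $0$. Since $\dot a_{12}$ has zeros tending to $0$, we must have $g(0)=0$, and so $a_{12}\to0$. For small $t\in G$ it follows that $a_{11}=1$ and $a_{12}=a_{21}=0$. Euler's identity now gives $\chi(t)=t$ at these points. Thus $\gam=\ti\gam$ and $a_{22}=1$. We conclude that
\be\label{onG}
S_0(t)=\ti S_0(t),\qquad J(t)=\ti J(t)\qquad\text{for all small }t\in G.
\ee

The first relation implies $w=\ti w$ near $x=0$. In cases (i) and (iii) this follows by Abel inversion, since $\pi S_0(t)=\int_0^t\sqrt{t-s}\,X'(s)\,ds$, where $X$ is the inverse function of $R^2-w$. In case (ii) it follows because $w-\ti w$ has one sign and $S_0$ is strictly monotone in $w$. Then $\Pi=\ti\Pi$ for small $t$, and \eqref{S1} turns the second relation into
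\[
(\sigma-\ti\sigma)t^{-1/2}+\frac12\int(p-\ti p)Q^{-1/2}dx=0\qquad\text{for small }t\in G,
\]
where the first term is absent in the Dirichlet case. Letting $t\to0$ gives $\beta=\ti\beta$. As before we then get $p=\ti p$ near $x=0$.

In particular, $\Psi$ is the identity for small $t$, and a good point $u$ has a partner with label $v=u$. So for every small $\tau$ there is a $\delta>0$ such that, for all large $T$, at least $\delta T^2$ points of $U_T([\tau,2\tau])$ label a mode $(\nu,k)$ which belongs to both $H$ and $\ti H$.

\emph{Step 3: continuation into the interior.} Let $a>0$ be maximal such that $w=\ti w$ and $p=\ti p$ a.e.\ on $(0,a)$, and suppose $a<\infty$. By Hypothesis \ref{hyp} we can choose $E_1$ and a small $\tau$ such that
\[
\esssup_{x>a}\max(w,\ti w)<E_1<R^2-2\tau.
\]
Let $m(\nu,k)=\phi'(a)/\phi(a)$, where $\phi$ is the solution of the differential equation in \eqref{ode} which is square integrable at infinity. We use this function in two regions:
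\begin{enumerate}
\item[(a)] $\nu$ is real and large, and $k\in\C$ satisfies $|k|\le\nu/\sqrt{E_1}$;
\item[(b)] $k\in\{0,1\}$, $|\nu|$ is large, and $|\arg\nu|\le\pi/5$.
\end{enumerate}
In both regions $V=\nu^2+p-k^2w$ satisfies $\re V\asymp|V|\asymp|\nu|^2$ on $(a,\infty)$. So $m$ is analytic there by the Lax--Milgram lemma, and testing the equation with $\E^{-|\nu|(x-a)}$ gives $m=O(|\nu|)$. The same applies to $\ti m$.

At a common mode from Step 2, both eigenfunctions solve the same initial value problem on $(0,a)$, up to a constant factor. Hence $m-\ti m$ vanishes there. There are $O(T)$ values of $\nu$ involved, all of size $\asymp T$, with $O(T)$ modes each. So for at least $\delta_1T$ of them the function $(m-\ti m)(\nu,\cdot)$ has at least $\delta_1T$ zeros in a disc whose radius is a fixed fraction, less than one, of the radius in (a). Dividing by the corresponding Blaschke product, we obtain for these $\nu$
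\be\label{small}
|(m-\ti m)(\nu,k)|\le\E^{-\delta_2T},\qquad k=0,1.
\ee

We extend this bound to all large real $\nu$. Fix $k\in\{0,1\}$. Map a truncated sector $\{|\arg z|<\pi/5,\ C^{-1}<|z|<C\}$, where $z=\nu/T$, conformally onto the unit disc, preserving the real axis. Then $(m-\ti m)/(C'T)$ becomes a function $f$ with $|f|\le1$. The points from \eqref{small} and the point $\nu=T$ are mapped into a fixed compact interval of $(-1,1)$.

Let $\delta_3>0$ be small. Taking the points from \eqref{small} at regular steps in their natural order, we select $n=\lfloor\delta_3T\rfloor$ of them with $|z_i-z_j|\ge|i-j|/(Cn)$, where $C$ does not depend on $\delta_3$. Let $B_i$ be the Blaschke product with zeros $z_j$, $j\ne i$. Then $|B_i(z_i)|\ge C_1^{-n}$ by Stirling's formula. The function $f-\sum_if(z_i)B_i/B_i(z_i)$ vanishes at all $z_i$. Therefore, on the compact interval,
\[
|f|\le\vartheta^n+2nC_1^n\E^{-\delta_2T}
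\]
with a fixed $\vartheta<1$. Choosing $\delta_3$ small and evaluating at $\nu=T$, we get
\[
(m-\ti m)(\nu,k)=O(\E^{-2\delta_4\nu}),\qquad \nu\to+\infty,\quad k=0,1,
\]
for some $\delta_4>0$.

Now $m(\nu,k)$ is the Weyl function of $-d^2/dx^2+p-k^2w$ on $(a,\infty)$ at the point $-\nu^2$. By \cite[Thm.~1.2]{si}, two bounded potentials on a half line whose Weyl functions at $-\nu^2$ differ by $O(\E^{-2\delta_4\nu})$ as $\nu\to+\infty$ agree a.e.\ on the initial interval of length $\delta_4$. Using $k=0$ and $k=1$ we get $p=\ti p$ and $w=\ti w$ a.e.\ on $(a,a+\delta_4)$. This contradicts the choice of $a$.
\end{proof}

\begin{remark}\label{rem:flip}
Let $H$ be smooth with $q=0$. Suppose that $w\ge w(x_1)=w(x_2)$ on an interval $[x_1,x_2]\subset(0,\infty)$, and that $w(x)=w(x_1+x_2-x)$ near its endpoints but not throughout. Reflecting $w$ on this interval gives a different smooth medium. At each regular level, a well which meets the interval is either reflected or contains all of it. Hence all functions $S_j$ are unchanged (cf.\ \cite{gh} for such constructions in one dimension). By Theorem~\ref{main}~(ii) the two media are nevertheless not isospectral.
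\end{remark}

\begin{remark}
For arbitrary $c$ and $q$ satisfying Hypothesis \ref{hyp}, the condition on the eigenvalues in (iii) holds for all but countably many $\beta$. Indeed, every eigenvalue of \eqref{ode} is a strictly increasing analytic function of $\beta\in\R$. If two of them with different $\nu$ were identical, the corresponding Weyl functions at $x=0$ would agree on an interval of values of $k^2$, and hence everywhere. But for very negative $k^2$ the Weyl function is strictly decreasing in $\nu$.
\end{remark}

\begin{remark}
For smooth positive radial $\varrho$ and $\lambda$, the operator $-\varrho^{-1}\nabla\cdot\lambda\nabla$ is unitarily equivalent to \eqref{H} with $c^2=\lambda/\varrho$ and $q=\lambda^{-1/2}\Delta\lambda^{1/2}$. Since $q$ determines the regular radial solution $\lambda^{1/2}$ up to a constant, Theorem~\ref{main} recovers both the density and the modulus up to a common factor.
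\end{remark}

\appendix

\section{Some asymptotics for the radial equation}\label{app}

Here we supply the two proofs which were postponed.

\begin{proof}[Proof of Lemma~\ref{lemBS}]
The number $n(\nu,k)$ is the Morse index of the quadratic form of \eqref{ode}. After subdividing the interval of levels, we can cut the half line at fixed points of $\{w<E\}$ into pieces containing one well each and an unbounded piece on which the form is positive for large $k$. By Dirichlet--Neumann bracketing it suffices to show that either condition at the cuts gives the index $\lfloor N+\mu_0+O(k^{-\infty})\rfloor$ on each bounded piece.

Let $x_E$ be the right end of a well and $X$ the next cut. On an interval ending at $X$ and containing no other turning point, we follow Cherry \cite{ch} and solve
\[
k^2\zeta(\zeta')^2-\tfrac12\{\zeta,x\}=p-k^2Q,\qquad \zeta\sim\sum_{j\ge0}k^{-2j}\zeta_j(x,E),
\]
where $\{\zeta,x\}$ is the Schwarzian derivative. The equation $\zeta_0(\zeta_0')^2=-Q$ has a smooth solution with $\zeta_0'>0$. In the variable $s=\zeta_0$ the further equations read $\zeta_j+2s\partial_s\zeta_j=g_j$ with known smooth $g_j$. They have the smooth solutions $\int_0^1g_j(s\vartheta^2)\,d\vartheta$.

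For an asymptotic sum $\zeta$, the functions $(\zeta')^{-1/2}\Ai(k^{2/3}\zeta)$ and $(\zeta')^{-1/2}\Bi(k^{2/3}\zeta)$ solve \eqref{ode} with $p$ changed by $O(k^{-\infty})$. This change is dominated by a change of $\nu^2$ by $\pm k^{-M}$, for any $M$. As the index is monotone in the potential, we may work with the changed equation.

In the solution satisfying either condition at $X$, the relative coefficient of $\Bi$ is exponentially small. On compact subsets of the well, this solution is therefore a multiple of $\omega^{-1/2}\sin(\theta+\frac\pi4)$, where $\omega=-\theta'$ and, up to an exponentially small error, $\theta$ is the Airy phase \cite[\S9.8]{dlmf}
\[
\theta\sim\tfrac23z^{3/2}\big(1-\tfrac5{32}z^{-3}+\cdots\big),\qquad z=-k^{2/3}\zeta.
\]
It has $\lfloor\theta(x)/\pi+\frac14\rfloor$ zeros in $[x,X)$. The expansion $\omega\sim\sum k^{1-2j}\omega_j$ is determined by $\omega^2=k^2Q-p+\omega^{1/2}(\omega^{-1/2})''$. This gives $\omega_0=Q^{1/2}$ and
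\[
\omega_1=-\tfrac5{48}\big(w'Q^{-3/2}\big)'-\tfrac1{48}w''Q^{-3/2}-\tfrac12p\,Q^{-1/2}.
\]
The coefficients of $\theta$ are half-integer powers of $x_E-x$ times smooth functions. Hence they are the Hadamard finite parts of $\int_x^{x_E}\omega_j$.

For an inner well we do the same from the left and add the two phases at an interior point. Sturm's oscillation theorem gives the claim with $\pi N$ equal to this sum and $\mu_0=\frac12$. For the outer well it gives the claim with
\[
\pi N=\theta(0)\quad(\beta=\infty),\qquad
\pi N=\theta(0)-\arctan\Big(\frac\sigma\omega+\frac{\omega'}{2\omega^2}\Big)\Big|_{x=0}\quad(\beta\ne\infty),
\]
and the stated values of $\mu_0$. Only odd powers of $k$ occur. Formula \eqref{S1} follows since the finite part of $\int w''Q^{-3/2}dx$ is $2\frac d{dE}\int w''Q^{-1/2}dx$.

By induction, $\omega_j$ is $Q^{1/2-3j}$ times a polynomial in $Q$, $p$, and the derivatives of $w$ and $p$, and at $Q=0$ this polynomial is a universal multiple of $(w')^{2j}$. For a shallow level, the substitution $Q=t\vartheta$, $0<\vartheta<1$, shows that $S_j=t^{3/2-3j}s_j(t)$ with $s_j$ smooth; the arctangent term has the same structure. It also shows that $s_j(0)$ has the same value as for $w=R^2-\gam x$, $p=0$, $\sigma=0$.

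In that model $\pi N$ is, up to a constant, the phase of $(\Ai,\Bi)$, respectively $(\Ai',\Bi')$, at $-z=-(k/\gam)^{2/3}t$. Up to sign, the derivatives of these phases are $1/(\pi(\Ai^2+\Bi^2))$ and $z/(\pi((\Ai')^2+(\Bi')^2))$. The expansions of the two denominators in powers of $z^{-3}$ have coefficients of modulus
\[
\frac{1\cdot3\cdots(6j-1)}{j!\,96^j}\qquad\text{and}\qquad\frac{6j+1}{6j-1}\cdot\frac{1\cdot3\cdots(6j-1)}{j!\,96^j},\qquad j\ge1,
\]
see \cite[\S9.8]{dlmf}. These series diverge, and hence so does $\sum s_j(0)z^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemdeep}]
Near the center, $w$ is a smooth function of $r^2$ with nonzero derivative. So for small $E$ there is only the outer well. Moreover, for large $x$ the quotient $w''/|w'|$ is a function $g(w)$ which is smooth up to $w=0$, and $p/|w'|$ is bounded. The part of $\int w''Q^{-1/2}dx$ beyond a large $x_1$ equals $\int_0^{w(x_1)-E}g(E+s)s^{-1/2}ds$, which is smooth up to $E=0$. Thus $S_1$ is bounded near $E=0$, while $\Pi$ is bounded below. Hence $J$ is bounded there. We may now restrict $E$ to $[\delta,R^2-t_0]$, and then all wells lie in a fixed interval $[0,X]$.

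(i) There are finitely many critical values. It suffices to follow one well as $E$ tends to such a value $E_0$ from one side. Put $\epsilon=|E-E_0|$. Suppose first that the limiting interval contains no critical point at level $E_0$, or that it reduces to a local maximum of $w$. Then $\int gQ^{-1/2}dx$ is smooth up to $E_0$ for every smooth $g$, and $\Pi(E_0)>0$. So $J$ is bounded.

Otherwise the limiting interval contains local minima $x_i$ at level $E_0$. In Morse coordinates $w=E_0+s^2$, a Taylor expansion of the integrand gives
\[
\int gQ^{-1/2}dx=A_g(E)\log\frac1\epsilon+B_g(E),\qquad A_g(E_0)=\sum_ic_i\,g(x_i),
\]
where $A_g,B_g$ are smooth up to $E_0$ and the $c_i>0$ do not depend on $g$. Both $w$ and $w''$ are positive at the $x_i$. With $\ell=\log(1/\epsilon)$ we obtain
\[
\Pi\asymp\ell,\quad |\Pi'|\asymp\epsilon^{-1},\quad |S_1|\asymp\epsilon^{-1},\quad |S_1'|\asymp\epsilon^{-2}.
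\]
Hence $|J|\asymp(\epsilon\ell)^{-1}$, $|J'|\asymp(\epsilon^2\ell)^{-1}$, and $|J^*|\asymp\ell^2|J|^3$. This proves (i).

(ii) Put $F(E)=\int w''Q^{-1/2}dx$. By \eqref{S1} we have $|J|\le C+C|F'|/\Pi$. Consider the function $h(x,s)=w(x)-s^2$ and let $\rho=|\nabla h|$, so that $\rho^2=(w')^2+4s^2$. A well corresponds to a component of the curve $h=E$, and $F$ is the integral of $w''$ over this component with respect to the measure $dx\,ds/dh$. By the divergence theorem, $F'$ is the integral of $\operatorname{div}(w''\rho^{-2}\nabla h)$ with respect to the same measure. For the outer well there is in addition a term from $x=0$, which is bounded since $t\ge t_0$. The divergence is $O(\rho^{-1}+|w''|\rho^{-2})$.

Let $\epsilon=\Lambda^{-2}$, and let $\cE_0$ be the set of levels whose curve meets $\{\rho<\epsilon\}$. On an interval of length $\epsilon$ containing a point with $|w'|<\epsilon$, the function $w$ varies by $O(\epsilon^2)$. Hence $\cE_0$ has measure $O(\epsilon)$, and
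\[
\sum_{\rm wells}\int_{\cE_0}\Pi\,dE\le C\int_0^X\int_{\cE_0}(w-E)_+^{-1/2}dE\,dx=O(\epsilon^{1/2})=O(\Lambda^{-1}).
\]
For the other levels the coarea formula gives
\begin{align*}
\sum_{\rm wells}\int_{E\notin\cE_0}|F'|\,dE&\le C+C\iint_{\rho\ge\epsilon}\big(\rho^{-1}+|w''|\rho^{-2}\big)\,dx\,ds\\
&\le C\log\frac1\epsilon+C\int_0^X\frac{|w''|}{|w'|+\epsilon}\,dx,
\end{align*}
where the double integral is taken over a bounded region.

Divide $[0,X]$ into intervals of length $\epsilon^{1/20}$. On each of them $w'$ is within $O(\epsilon)$, in the $C^1$ norm, of a polynomial of bounded degree. Such a polynomial has a bounded number of intervals of monotonicity, and each of these contributes $O(\log\frac1\epsilon)$ to the last integral. So the right-hand side is $O(\epsilon^{-1/16})=O(\Lambda^{1/8})$. Finally, for large $\Lambda$ we have $\Pi\le C|F'|/\Lambda$ wherever $|J|\ge\Lambda$, and (ii) follows.
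\end{proof}

\end{document}
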